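# Bose-Einstein condensation at the surface of a dense trapped hard sphere gas: An exact ground state analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The condensate of hard sphere bosons in a spherical harmonic trap is analyzed in the exact ground state, beyond the dilute regime. The natural orbital of highest occupation is proved to lie in a thin shell at the surface of the cloud. For $N$ atoms of diameter $a$ in a trap of length $a_{ho}$, the condensate fraction and the relative width of the shell both equal $N^{-2/3}(a_{ho}/a)^4$, up to powers of $\ln N$. The result holds for $N^{-1/6}\ll a/a_{ho}\ll N^{-1/12}$, with logarithmic margins, when $N$ is fixed by a chemical potential. No trial function, local density approximation or assumption of crystalline order is used.

## I. INTRODUCTION

In most experiments on Bose-Einstein condensation (BEC) in traps the gas is very dilute. Nearly all atoms then share one orbital, which peaks at the center of the trap [1]. In the Thomas-Fermi approximation the central gas parameter is proportional to $N^{2/5}(a/a_{ho})^{12/5}$, so the dilute regime ends when $a/a_{ho}$ reaches $N^{-1/6}$. This paper determines the size and location of the condensate beyond that point.

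DuBois and Glyde [2] studied the question by variational Monte Carlo, diagonalizing the one-body density matrix (OBDM) of a Gaussian-Jastrow trial function. For 64 atoms they found that the condensate moves from the center to the edge of the cloud as $a$ grows. Their later diffusion Monte Carlo calculation [3] showed the same behavior for 128 atoms. A similar effect had been computed for helium droplets by Lewart et al. [4].

Ziegler and Shukla [5] obtained depletion at the trap center from a slave boson theory. Yukalov and Yukalova [6] obtained it from a self-consistent Hartree-Fock-Bogoliubov theory in the local density approximation. Neither approximation is controlled at high density.

Lieb and Seiringer [7] proved BEC in a trap in the Gross-Pitaevskii limit, and optimal rates are now known there [8]. In that limit the gas parameter tends to zero everywhere. A recent OpenAI preprint [9] proves ground state BEC for the uniform hard sphere gas at small fixed density. These theorems do not cover a cloud with a dense core.

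Here we prove the effect found in Ref. [2] for the exact ground state and determine its dependence on $N$ and $a/a_{ho}$. The main new step is a bound on the occupation of *every* orbital in the dense core. It starts from the free volume idea of Penrose and Onsager [10] and combines a bound on vacancies with a pointwise bound on the density. We then show that an orbital in the surface layer has a much larger occupation. This second step follows the strategy of Ref. [9], in which Brownian paths are reconnected along random routes. That strategy has antecedents in Refs. [11-13]. The theorem of Ref. [9] does not apply in a trap, so we give a complete argument.

Section II defines the system and derives three energy inequalities. Section III states and proves the results, and Sec. IV discusses them.

## II. BOSONS IN A HARMONIC TRAP

### A. The System

We measure lengths in units of $a$ and energies in units of $\hbar^2/2ma^2$. With $a_{ho}=(\hbar/m\omega_{ho})^{1/2}$, the Hamiltonian of $n$ atoms is

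$$H_n=\sum_{i=1}^n\big(-\Delta_i+V(x_i)\big),\qquad V(x)=(a/a_{ho})^4|x|^2, \tag{1}$$

with Dirichlet conditions on the set where all $|x_i-x_j|>1$. This set is connected. The ground state is therefore unique and positive, and hence symmetric and rotation invariant. In particular, its energy $E_n$ also bounds the energy of unsymmetrized states from below.

Fix a chemical potential $\mu$. Let $N$ be any minimizer of $E_n-\mu n$, let $E_*$ be the minimum, and let $\Psi$ be the normalized ground state of $H_N$. Then

$$K:=H_n-\mu n-E_*\ge0\quad\text{for every }n,\qquad K\Psi=0. \tag{2}$$

Define the radius $R$ by $\mu=(a/a_{ho})^4R^2$, and put

$$W(x)=\mu-V(x)=\mu\Big(1-\frac{|x|^2}{R^2}\Big),\qquad F=\frac{2\mu}{R},\qquad \Lambda=\lceil\ln R\rceil .$$

Thus $W$ is the local chemical potential, and $|\nabla W|\le F$ where $W\ge0$. Throughout we assume that $R$ exceeds an absolute constant and that

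$$1\le\mu\le R\,\Lambda^{-45}. \tag{3}$$

The letters $c,C$ denote positive absolute constants, and $f\asymp g$ means $cg\le f\le Cg$. We write $K[\Phi]$ for the quadratic form of $K$ and $\langle f\rangle_\Phi=\int f|\Phi|^2$. Probabilities refer to $\Psi^2$. An event is *negligible* if its probability is at most $Ce^{-c\Lambda^2}$; a union of $R^C$ such events is again negligible. For a configuration $X$, $d(y,X)$ is the distance from $y$ to the nearest atom. We often use that a unit cube holds at most $C$ atoms.

### B. Wave Function

The first inequality is an estimate of Agmon type [14]. Gradients include all coordinates.

**Lemma 1.** Let $G(X)$ be bounded and Lipschitz. Let $U$ satisfy $2|\nabla G|^2\le U$ and $0<U_0\le U\le U_1$ on $\{G>0\}$. If $K[\Phi]\ge\langle U\rangle_\Phi$ for all $\Phi$ vanishing on $\{G\le0\}$, then $P(G\ge s)\le U_1/(U_0\sinh^2s)$ for $s>0$.

*Proof.* Take $f=\sinh G_+$. Since $K\Psi=0$,

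$$\langle Uf^2\rangle_\Psi\le K[f\Psi]=\langle|\nabla f|^2\rangle_\Psi\le\tfrac12\langle Uf^2\rangle_\Psi+\tfrac12U_1 .\qquad\square$$

The second inequality comes from adding atoms. It extends the normalized insertion used in Ref. [9] to several optional insertions.

**Lemma 2.** Let $g_j(y,X)$ be finitely many real, bounded Lipschitz functions, supported in $y$ on bounded sets at mutual distance at least 1. Suppose $g_j=0$ when $d(y,X)\le1$ and $\Phi(X)\ne0$. With $Z_j=\int g_j^2\,dy$,

$$K[\Phi]\ge\sum_j\Big\langle\frac1{1+Z_j}\int\big(Wg_j^2-|\nabla g_j|^2\big)dy\Big\rangle_\Phi .$$

*Proof.* The vector $e_j(X)=(1,g_j)/\sqrt{1+Z_j}$ is a unit vector in $\mathbb R\oplus L^2(\mathbb R^3)$. The state $\Phi\otimes e_1\otimes e_2\otimes\cdots$ is a direct sum of allowed wave functions with different numbers of atoms, so its energy is nonnegative by (2). Cross terms vanish because $e_j\perp\nabla_Xe_j$. Finally, $\|\nabla_Xe_j\|^2\le\|\nabla_Xg_j\|^2/(1+Z_j)$. $\square$

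The third comes from removing atoms. If $\sum_b\chi_b^2=1$ and $\Phi_{\mathbf b}=\Phi\prod_i\chi_{b_i}(x_i)$, the standard localization formula reads

$$K[\Phi]=\sum_{\mathbf b}K[\Phi_{\mathbf b}]-\sum_{i,b}\langle|\nabla\chi_b(x_i)|^2\rangle_\Phi . \tag{4}$$

**Lemma 3.** Let $\chi$ and $\bar\chi=(1-\chi^2)^{1/2}$ be Lipschitz, and let $r>1$. If $t_i$ is the distance from $x_i$ to its nearest neighbor, then

$$K[\Phi]\ge\sum_i\Big\langle\chi(x_i)^2\big(3r^{-3}1_{t_i\le r}-W(x_i)\big)-|\nabla\chi(x_i)|^2-|\nabla\bar\chi(x_i)|^2\Big\rangle_\Phi .$$

*Proof.* Use (4), and apply (2) to the atoms assigned to $\bar\chi$. For each remaining atom use Dyson's bound $-\Delta_i\ge3r^{-3}1_{t_i\le r}$ [15]. That bound follows by integrating $|f(s)|^2\le\int_1^s|f'(t)|^2t^2dt$, valid when $f(1)=0$, along rays in the Voronoi cells of the other atoms. $\square$

Let $\rho$ be the density of $\Psi$. Taking $\Phi=\Psi$, with $\chi$ rising from 0 at $|x|=R$ to 1 at $|x|=R+1$, gives

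$$\int_{|x|>R+1}|W|\rho\le CR^2 . \tag{5}$$

Hence $N\le CR^3$. Placing single atoms in separated boxes of large fixed size inside $|x|<R/2$ gives $E_*\le-c\mu R^3$, while $E_*\ge-\mu N$. Therefore

$$N\asymp R^3,\qquad \mu\asymp N^{2/3}(a/a_{ho})^4 . \tag{6}$$

### C. Condensate and Natural Orbitals

The OBDM is $\gamma(x,y)=N\int\Psi(x,X)\Psi(y,X)\,dX$. Its largest eigenvalue $N_0$ is the condensate number, and the corresponding normalized eigenfunction $\phi_0$ is the condensate orbital [10]. The largest occupation of an orbital supported in a set $A$ is

$$\mathcal N(A)=\|1_A\gamma1_A\|=\|\gamma^{1/2}1_A\gamma^{1/2}\| .$$

The second form shows that $\mathcal N$ is subadditive and that

$$N_0\int_A\phi_0^2\le\mathcal N(A)\le\int_A\rho . \tag{7}$$

## III. RESULTS

**Theorem.** Under (3), the exact ground state satisfies

$$\frac{c\,\Lambda^{-56}}{\mu}\le\frac{N_0}{N}\le\frac{C\Lambda^{6}}{\mu}. \tag{8}$$

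Moreover, for every $M\ge\Lambda^6$,

$$\int_{|W|\ge M}\phi_0^2\le C\Lambda^{62}M^{-1/6}. \tag{9}$$

For example, take $M=\Lambda^{378}$ and $\mu\gg M$. All but $C/\Lambda$ of the weight of $\phi_0$ then lies within $RM/\mu$ of the sphere $|x|=R$. This shell holds a vanishing fraction of the atoms.

The theorem follows from two estimates.

**Proposition 1.** For $M\ge\Lambda^6$, $\ \mathcal N(\{|W|\ge M\})\le C\Lambda^6M^{-1/6}R^3/\mu$.

**Proposition 2.** $N_0\ge c\Lambda^{-56}R^3/\mu$.

Indeed, the set $\{|W|<\Lambda^6\}$ holds at most $C\Lambda^6R^3/\mu$ atoms. Subadditivity and the propositions give (8), and (7) then gives (9).

### A. Depletion of the Core

Let $D(X)=\{y:d(y,X)>1\}$ be the free volume of a configuration.

**Lemma 4.** Let $\Lambda^6\le u\le\mu$, $L=\lfloor\sqrt u/\Lambda^2\rfloor$ and $\delta=1/L$. Let $Q$ be a cube of side $L$ that meets $\{u\le W<2u\}$. Outside a negligible event,

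$$|D(X)\cap Q|\le C\delta^3|Q|\le C\Lambda^6u^{-3/2}|Q| .$$

*Proof.* Let $Q_t$ be $Q$ enlarged by $t$ on each side. On $Q_{20}$ we have $u/2\le W\le3u$.

*There are no deep holes.* Fix $x\in Q_{10}$, and let $g$ be the normalized lowest Dirichlet mode of the ball $B(x,\delta/4)$. Its kinetic energy is at most $Cu/\Lambda^4$. Lemma 2 gives $K[\Phi]\ge(u/8)\|\Phi\|^2$ for $\Phi$ supported where $d(x,X)>1+\delta/4$. Apply Lemma 1 with

$$G=\tfrac14\sqrt u\,\min\{d(x,X)-1-\delta/4,\ \delta\}.$$

It shows that $d(x,X)\ge1+\delta/2$ is negligible. Using a net of points $x$, we obtain outside a negligible event

$$d(y,X)<1+\delta\quad\text{for all }y\in Q_{10}. \tag{10}$$

*There are few holes.* Divide $Q$ into unit cells $\mathsf c$. Put $h_{\mathsf c}(X)=\max_{y\in\mathsf c}d(y,X)$, and let $n_*$ count the cells with $h_{\mathsf c}>1-\delta/4$. We claim that for every $\Phi$,

$$K[\Phi]\ge\langle cu\,n_*-CuL^2\rangle_\Phi . \tag{11}$$

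Use (4) with three functions of bounded gradient. Let $\chi_1$ equal 1 on $Q_2$ and vanish outside $Q_3$. Let $\chi_3$ vanish on $Q_6$ and equal 1 outside $Q_7$. Then $\chi_2$ is supported in $Q_7\setminus Q_2$, and the localization error is at most $CL^2$.

In each term, fix the positions of the atoms assigned to $\chi_2$ and discard these atoms. There are at most $CL^2$ of them, so this costs at most $CuL^2$. Next, dilate the atoms assigned to $\chi_1$ by the factor $1+\delta$ about the center of $Q$. They stay in $Q_4$, so no overlap is created. Their kinetic energy decreases, and their potential energy rises by at most $CFL^3\le CuL^2$.

Let $\mathsf c'$ be the dilated cell and $X'$ the new configuration. If $\mathsf c$ was counted in $n_*$, then $\mathsf c'$ contains a point with $d(y,X')\ge1+\delta/2$. Define

$$g_{\mathsf c}=\delta\sinh\Big(\sqrt{u/8}\,\min\big\{(d(y,X')-1)_+,\ (1-\operatorname{dist}(y,\mathsf c'))_+\big\}\Big).$$

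On its support $|\nabla g_{\mathsf c}|^2\le\frac u4(g_{\mathsf c}^2+\delta^2)$. Hence

$$\int(Wg_{\mathsf c}^2-|\nabla g_{\mathsf c}|^2)\,dy\ge\tfrac u4Z_{\mathsf c}-Cu\delta^2 .$$

For a counted cell, $Z_{\mathsf c}\ge c\delta^5e^{c\Lambda^2}\ge1$. Apply Lemma 2 to each of the 125 sublattices of cells with spacing 5, and average. Summing over the terms of (4) proves (11).

Let $\vartheta$ rise linearly from 0 at $1-\delta/4$ to 1 at 1, and be constant elsewhere. Put $G_0=\sum_{\mathsf c}\vartheta(h_{\mathsf c})\le n_*$. Each atom affects boundedly many terms, so

$$|\nabla G_0|^2\le C\delta^{-2}n_*\le Cun_*/\Lambda^4 .$$

Apply Lemma 1 with $G=G_0-C'L^2$ and $U=cun_*/2$, where $C'$ is large. Since $L\ge\Lambda$, the event $G\ge L^2$ is negligible. Thus $D(X)$ meets at most $CL^2$ cells.

*Each hole is small.* A unit cell meets at most $C$ Voronoi cells, by (10). Each of these lies within $1+\delta$ of its atom, which we place at the origin. It is therefore a polytope with at most $C$ faces and vertices. If it contains a point $y$ with $|y|>1$, then some vertex $v$ satisfies $v\cdot y/|y|>1$. The angle between $y$ and $v$ is then at most $C\sqrt\delta$. So the part of the polytope outside the unit ball has solid angle at most $C\delta$ and thickness at most $\delta$.

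Combining the last two steps gives $|D(X)\cap Q|\le CL^2\delta^2=C\delta^3|Q|$. $\square$

An orbital could still exploit this free volume if the density were sharply layered. The next lemma limits layering.

**Lemma 5.** If $W(x)\ge1$ and $|x|\ge2$, then $\rho(x)\le Cm(x)$, where $m(x)=\big(W(x)R^2/|x|^2\big)^{1/3}$.

*Proof.* Let $f(r)$ be smooth and nondecreasing, zero near the origin and constant at large $r$. Put $Y(x)=f(|x|)x/|x|$. Its derivative matrix $DY$ is symmetric and nonnegative. For $\epsilon\ge0$ the map $x\mapsto x+\epsilon Y(x)$ therefore increases distances, and transporting $\Psi$ unitarily by it gives an allowed state. The energy derivative at $\epsilon=0$ must be nonnegative:

$$-2\sum_i\int\nabla_i\Psi\cdot DY(x_i)\nabla_i\Psi+\frac12\int\rho\,\Delta\operatorname{div}Y+\int\rho\,Y\cdot\nabla V\ge0 .$$

The first term is nonpositive and may be dropped. Since $\rho$ is radial, the second equals $2\pi\int f'(r^2\rho''-2\rho)\,dr$ in the sense of distributions. As $f'\ge0$ is arbitrary,

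$$\rho''(r)\ge-\frac2{r^2}\int_r^\infty\rho(s)V'(s)s^2\,ds . \tag{12}$$

On $r<s<R+1/F$ we have $V'\le2F$. By the hard core, this range contributes at most $CFR^2(R-r+1/F)\le CR^2(1+W(r))$ to the integral. Beyond it $V'\le2F|W|$, and (5) applies.

Thus $\rho''\ge-Cm(x)^3$ on the interval of half-width $\sigma=1/m(x)\le1$ about $|x|$. The corresponding spherical layer holds at most $C|x|^2$ atoms, so the mean of $\rho$ on the interval is at most $C/\sigma$. It follows that $\rho(x)\le C/\sigma+Cm^3\sigma^2\le Cm$. $\square$

*Proof of Proposition 1.* By (5) and (7), the region $W\le-M$ contributes at most $CR^2/M$. We may now assume $M\le\mu$. The ball $|x|<\sqrt R$ contributes at most $CR^{3/2}$. Both amounts are below the claimed bound, so it remains to treat

$$A=\{W\ge M,\ |x|\ge\sqrt R\}.$$

For $u=M,2M,4M,\dots$, cover $A\cap\{u\le W<2u\}$ by disjoint cubes as in Lemma 4. On each cube $m$ varies by a bounded factor. The cubes lie in $\{u/2\le W\le3u\}$, where $\int m\le Cu^{4/3}R^3/\mu$. Outside a negligible event $\mathcal B$, therefore,

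$$\int_{D(X)\cap A}m\le C\Lambda^6\frac{R^3}\mu\sum_uu^{4/3-3/2}\le C\Lambda^6M^{-1/6}\frac{R^3}\mu=:b . \tag{13}$$

Let $\phi$ be normalized and supported in $A$. The part $\Psi1_{\mathcal B}$ has an OBDM of trace $NP(\mathcal B)\le1$, so it suffices to treat $\tilde\Psi=\Psi1_{\mathcal B^c}$.

Fix the positions $X'$ of $N-1$ atoms such that $\tilde\Psi(\cdot,X')\not\equiv0$. Removing one atom enlarges the free volume by at most a unit ball, and $m\le R^{2/3}\le b$ on $A$. Hence $\int_{D(X')\cap A}m\le Cb$. Since $\Psi(\cdot,X')$ is supported in $D(X')$, the Schwarz inequality and Lemma 5 give

$$N\int dX'\Big|\int\phi(y)\tilde\Psi(y,X')\,dy\Big|^2\le Cb\int\frac{|\phi|^2\rho}{m}\le Cb .\qquad\square$$

### B. Paths in the Surface Layer

We now set

$$\xi=\Lambda^{14},\quad w=\xi^{-2},\quad T=\xi^2,\quad r_0=\Lambda^{11},\quad r_1=\Lambda^7,$$

$$\mathcal S=\{w\le W\le2w\},\qquad\mathcal S'=\{w/2\le W\le4w\}.$$

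Here $\xi$ plays the role of the healing length, and a volume $\xi^3$ will hold of order $w\xi^3=\xi$ atoms. By (3), $F\xi^3\le2\Lambda^{-3}$, so $\mathcal S'$ contains every point within $\Lambda^2\xi$ of $\mathcal S$. We call a point *near* $\mathcal S$ if it is within half that distance. Also $|\mathcal S|\asymp|\mathcal S'|\asymp wR^3/\mu$.

Let $p_t$ and $h_t$ be the kernels of $e^{t\Delta}$ and $e^{t(\Delta+W)}$. The concave function $W$ lies below its tangent plane at $x$. With $k=\nabla W(x)$, the Feynman-Kac formula gives

$$h_t(x,y)\le p_t(x-y)\,e^{tW(x)+tk\cdot(y-x)/2+|k|^2t^3/12}\le C\xi^{-3}e^{-|x-y|/\xi} \tag{14}$$

for $x\in\mathcal S'$ and $T\le t\le3T$.

**Lemma 6.** (a) For $k\le2\Lambda^2$, the $k$-point correlation function satisfies $\rho_k\le(Cw)^k$ when all its arguments lie in $\mathcal S'$.

(b) There is a constant $A$ such that, for $x_0\in\mathcal S$, the ball $B(x_0,A\xi)$ holds at least $\xi$ atoms outside a negligible event.

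*Proof.* (a) For $x_0\in\mathcal S'$, take $\chi^2=\frac12e^{-|x-x_0|/\xi}$ and $3r^{-3}=7w$ in Lemma 3. Put $G_0=\sum_i\chi(x_i)^2\le C\xi^3$.

Atoms with $t_i>r$ contribute at most $C\xi^3/r^3\le C\xi$ to $G_0$. We have $W\le5w$ within $w/F\ge\Lambda^3\xi/2$ of $x_0$, and the atoms beyond that distance contribute less than $w\xi$ to $\sum\chi^2W$. The gradient terms are at most $wG_0/2$. Hence

$$K[\Phi]\ge\langle\tfrac32wG_0-Cw\xi\rangle_\Phi,\qquad|\nabla G_0|^2\le\tfrac12wG_0 .$$

Lemma 1, with $G=G_0-C'\xi$ and $U=wG_0$, gives $P(G_0\ge(C'+1)\xi)\le C\xi^2e^{-2\xi}$. Thus $\langle G_0^k\rangle_\Psi\le(C\xi)^k$.

Now write $\Psi=e^{-TK}\Psi$ as a path integral, and drop all hard core constraints involving the first $k$ atoms. By (2), the evolution of the other atoms is a contraction. Taking the norm in their coordinates gives

$$\sqrt{\rho_k(x_1,\dots,x_k)}\le\int\prod_ih_T(x_i,y_i)\sqrt{\rho_k(y_1,\dots,y_k)}\,dy ,$$

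a form of the Hoffmann-Ostenhof inequality [16]. By (14) and the inequalities of Schwarz and Hölder, $\rho_k\le(C\xi^{-3})^k(C\xi)^k$.

(b) Let $f$ fall linearly from 1 on $B(x_0,A\xi/2)$ to 0 outside $B(x_0,A\xi)$. Put $G=2\sqrt\xi-(\sum_if(x_i)^2)^{1/2}$, so that $|\nabla G|^2\le4w/A^2$. Where $G>0$, the smaller ball holds fewer than $4\xi$ atoms.

Let $g_0$ be the normalized lowest Dirichlet mode of $B(x_0,A\xi/4)$, and take $g=2g_0(y)\min\{(d(y,X)-1)_+,1\}$. On $\{G>0\}$ we have $Z\ge1$ and $\int|\nabla g|^2dy\le Cw/A^2$. For large $A$, Lemma 2 allows $U=w/8$ in Lemma 1. So $G\ge\sqrt\xi$ is negligible. $\square$

Let $d\zeta$ be Wiener measure with generator $\Delta$ and Lebesgue-distributed starting point. For an unordered family $\omega$ of $n$ paths on a time interval $[s,t]$, put

$$\lambda(d\omega)=\frac1{n!}\,1_{\text{no collision}}\prod_{\zeta\in\omega}e^{\int W(\zeta)}\,d\zeta .$$

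The ground state defines a stationary law on families of $N$ paths,

$$P(d\omega)=\mathcal A(\omega(s),\omega(t))\,\lambda(d\omega),\qquad\mathcal A(X,Y)=N!\,e^{(t-s)E_*}\Psi(X)\Psi(Y). \tag{15}$$

All time intervals below have integer endpoints and length at most $3T$. We need three facts about $P$.

First, call a path *regular* if its oscillation on every integer subinterval $J$ is at most $\Lambda\sqrt{|J|}$. Conjugating $K$ by $e^{k\cdot x_i}$ lowers the real part of its form by $|k|^2$ [17]. Each path therefore satisfies $E\,e^{k\cdot(\zeta(t)-\zeta(s))}\le e^{|k|^2|t-s|}$. By dyadic chaining, the presence of an irregular path is negligible. A regular path that comes near $\mathcal S$ stays in $\mathcal S'$.

Second, let $0\le g\le g_{\max}$ be a function of one path that vanishes unless the path stays in $\mathcal S'$. Drop the constraints on $k$ selected paths, and use the contraction property and Lemma 6(a) at both ends. This gives

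$$E\sum_{\text{distinct}}g(\zeta_1)\cdots g(\zeta_k)\le\bar g^{\,k},\qquad\bar g=Cw\int g\,d\zeta .$$

As for a Poisson process, it follows that $E(\sum g)^k\le(\bar g+kg_{\max})^k$. Taking $k=\Lambda^2$, we have outside a negligible event

$$\sum_{\zeta\in\omega}g(\zeta)\le e\,(\bar g+\Lambda^2g_{\max}). \tag{16}$$

Let $o_j(\zeta)$ be one plus the oscillation of $\zeta$ during the times within 1 of $j$. Call a family *sparse* if all its paths are regular and

$$\sum_{\zeta(j)\in B}o_j(\zeta)^3\le C_0\Lambda^5 \tag{17}$$

for all integer times $j$ and all balls $B$ of radius $r_0$ centered near $\mathcal S$. Since $wr_0^3=\Lambda^5$ and $o_j\le C\Lambda$, (16) shows that non-sparse families are negligible for large $C_0$.

Third, call a point *isolated* from a family at a given time if it is at distance at least $3r_1$ from the family's positions at that time. Consider a ball of radius $C\xi$ near $\mathcal S$. By Lemma 6(a), the expected number of $k$-tuples of disjoint pairs in it at distance below $3r_1$ is at most $(Cw^2\xi^3r_1^3)^k=(C\Lambda^7)^k$. Taking $k=\Lambda^2$, a maximal set of such pairs has size at most $C\Lambda^7$ outside a negligible event. Every non-isolated atom is within $3r_1$ of a member of this set. By (17), the ball then holds at most

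$$C\Lambda^{12}\ll\xi \tag{18}$$

atoms that are not isolated from the others.

**Lemma 7.** Fix a constant $A'$. Let $\eta$ be sparse, with $2C_0$ in place of $C_0$, on an interval of length between $T$ and $3T$. Let $\pi$ be a curve on this interval with speed at most $A'/\xi$, within $A'\xi$ of $\mathcal S$. Suppose its endpoints $z,z'$ are isolated from $\eta$.

(a) The regular paths from $z$ to $z'$ that avoid $\eta$ and stay within $\xi$ of $\pi$ have Wiener weight at least $c\xi^{-3}$.

(b) Let $\zeta$ be a regular path from which $z,z'$ are isolated. The regular paths from $z$ to $z'$ that collide with $\zeta$ have weight at most $C\Lambda^{-3}\xi^{-3}$.

The constants may depend on $A'$.

*Proof.* Let $\beta$ be free Brownian motion started at $z$ at time 0. If $\beta$ is regular, it cannot collide with $\zeta$ before time $\Lambda^{12}$, because each path moves at most $r_1$.

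A later collision during $[j,j+1]$ forces $|\beta(j)-\zeta(j)|$ to be at most $o_j(\zeta)$ plus the oscillation of $\beta$ on that interval. This oscillation is independent of $\beta(j)$ and has a bounded third moment. For regular paths the whole distance is at most $C\Lambda\ll\sqrt j$. The probability of such a collision, with $\beta$ regular, is therefore at most

$$C\,o_j(\zeta)^3\,p_{2j}(\zeta(j)-z).$$

Summing over $j\ge\Lambda^{12}$ gives $C\Lambda^{-3}$. Summing instead over the paths of $\eta$ within reach of $\beta$, by (17), gives $C(w+\Lambda^5j^{-3/2})$ for each $j$. Up to time $t$ the total is $C(wt+\Lambda^{-1})$.

Consider a Brownian bridge of duration $t$ with endpoints at distance $O(\sqrt t)$. Each half has bounded density relative to free motion from its endpoint. Both estimates therefore hold for bridges, and irregular bridges have negligible probability. This proves (b).

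For (a), divide the interval into pieces of integer length between $\epsilon T$ and $2\epsilon T$, with $\epsilon$ a small constant. At each dividing time choose a point within $\sqrt{\epsilon T}$ of $\pi$ and isolated from $\eta$. By (17), isolation excludes a fraction at most $Cwr_1^3\ll1$ of the choices. Successive points are within $3\sqrt{\epsilon T}$ of each other.

For small $\epsilon$, each connecting bridge avoids $\eta$ and stays within $\xi$ of $\pi$ with probability at least $1/2$. Integrating over the boundedly many intermediate points gives weight $c\xi^{-3}$. Removing the irregular paths does not affect this bound. $\square$

### C. Coherence along the Surface

Fix $x_*,y_*\in\mathcal S$ whose directions make an angle between $1/2$ and 1. We shall prove

$$\Gamma:=\int_{B(x_*,\xi)}dx\int_{B(y_*,\xi)}dy\ \gamma(x,y)\ge c\,\xi^4 . \tag{19}$$

Integrating (19) over $x_*,y_*$ gives $\langle1_{\mathcal S'},\gamma1_{\mathcal S'}\rangle\ge cw|\mathcal S|^2$. Thus $N_0\ge cw|\mathcal S|\ge cw^2R^3/\mu$, which is Proposition 2.

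**The graph.** Put $x_*,y_*$ on the equator at longitudes 0 and $2n\theta$, with $10\xi/R\le\theta\le20\xi/R$. For $0\le j\le2n$ and $|l|\le n$, let the vertex $(j,l)$ have longitude $j\theta$, latitude $l\theta$ and radius $|x_*|+(|y_*|-|x_*|)j/2n$. The edges of *stage* $j$ join $(j-1,l)$ to $(j,l')$ when $|l-l'|\le1$. All vertices lie in $\mathcal S$, and edges have length at most $C\xi$.

The *tube* of an edge $e$ is the set within $2\xi$ of its segment. Two edges are *neighbors* if their tubes are within $3r_1$. Edges whose stages differ by two or more are never neighbors.

An *$e$-path* is a regular path on $[0,T]$ in the tube of $e$. It starts within $\xi$ of the endpoint of $e$ with even $j$ and ends within $\xi$ of the other endpoint. An $e$-path in a family is *admissible* if both its endpoints are isolated from the other paths. A family of $N$ paths on $[0,T]$ is *good* if it is sparse and has at least $c_0\xi$ admissible $e$-paths for every edge $e$.

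**Lemma 8.** For small $c_0$, the family is good with probability at least $1/2$.

*Proof.* Work on $[-T,2T]$, and let $v$ be the even endpoint of $e$. Call a path a *candidate* if it starts in $B(v,A\xi)$, ends in $B(v,A''\xi)$, and has isolated endpoints. For large $A''$, (16) shows that at most $\xi/4$ paths start in the first ball and end outside the second. By Lemma 6(b) and (18), the family is sparse and has at least $\xi/2$ candidates outside a negligible event $\mathcal B$.

Condition on the endpoints of a candidate and on the other paths, assumed sparse. The total weight of the candidate's possible trajectories is at most $C\xi^{-3}$, by (14). Apply Lemma 7(a) to a curve that follows $e$ during $[0,T]$. It shows that the restriction to $[0,T]$ is an $e$-path with conditional probability at least some $c_1\in(0,1)$.

Let $n_e$ be the number of $e$-paths. Summing over the choice of the path gives

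$$(k+1)P(n_e=k+1)\ge c_1(\xi/2-k)\,P(n_e=k,\ \mathcal B^c).$$

For $k+1\le c_1\xi/8$ this implies $P(n_e=k)\le P(\mathcal B)+\frac12P(n_e=k+1)$. By iteration, $n_e\le c_1\xi/16$ is negligible. Now subtract the non-isolated paths using (18), and take the union over edges. $\square$

For an $e$-path $\sigma$, let $q_e(\sigma;\eta)$ be the weight, including $e^{\int W}$, of all $e$-paths with the same endpoints that avoid $\eta$. For $\sigma\in\omega$ put $s_e(\sigma)=1/q_e(\sigma;\omega\setminus\sigma)$ if $\sigma$ is an admissible $e$-path, and $s_e(\sigma)=0$ otherwise. Define

$$Z_e(\omega)=\sum_{\sigma\in\omega}s_e(\sigma).$$

Adding or deleting an $e'$-path affects these quantities only if $e'$ is a neighbor of $e$. A *modification* of a family is obtained by at most two such operations per stage.

**Lemma 9.** If $\tilde\omega$ is a modification of a good family $\omega$, then $s_e\asymp\xi^3$ on its admissible $e$-paths, and

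$$Z_e(\tilde\omega)=\big(1+O(\Lambda^{-3})\big)Z_e(\omega)\asymp\xi^4 .$$

*Proof.* Modifications are sparse with constant $2C_0$. So $s_e\asymp\xi^3$ by Lemma 7(a) and (14), and $Z_e(\omega)\asymp\xi^4$. Boundedly many operations affect $e$. Each creates or destroys at most $C\Lambda^5$ admissible paths, by (17). It changes the other terms by a factor $1+O(\Lambda^{-3})$, by Lemma 7(b). $\square$

**Reconnecting paths.** A *route* $\alpha$ is a chain of edges $e_1,\dots,e_{2n}$ from $x_*$ to $y_*$, one in each stage. Let $B_0,\dots,B_{2n}$ be the balls of radius $\xi$ about its vertices, and write $s_i,Z_i$ for $s_{e_i},Z_{e_i}$. Define a measure $Q_\alpha$ as follows.

1. Take a family $\eta$ of $N-n$ paths, sparse with constant $2C_0$, with weight $\lambda(d\eta)$.
2. Take points $z_i\in B_i$ with Lebesgue measure, isolated from $\eta$ at time 0 for even $i$ and at time $T$ for odd $i$.
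3. For each $i\ge1$, independently draw an $e_i$-path $\sigma_i$ with endpoints $z_{i-1},z_i$ that avoids $\eta$. Use the normalized law $\beta_i$ proportional to $e^{\int W}d\sigma_i$.

Put $x=z_0$, $y=z_{2n}$, and

$$\omega=\eta\cup\{\sigma_i:i\text{ odd}\},\qquad\omega'=\eta\cup\{\sigma_i:i\text{ even}\}.$$

Tubes of equal parity are separated, so both families are free of collisions. They have the same final points, and $\omega'(0)=\omega(0)-x+y$. Absorbing either set of paths into $\lambda$ gives two exact representations:

$$Q_\alpha=\lambda(d\omega)\sum_{\sigma_{\rm odd}\subset\omega}\ \prod_{i\ \rm odd}s_i(\sigma_i)\ dy\prod_{i\ \rm even}\beta_i(d\sigma_i), \tag{20}$$

$$Q_\alpha=\lambda(d\omega')\sum_{\sigma_{\rm even}\subset\omega'}\ \prod_{i\ \rm even}s_i(\sigma_i)\ dx\prod_{i\ \rm odd}\beta_i(d\sigma_i). \tag{21}$$

Here $x$ and $y$ range over the isolated points of their balls, which fill at least half the volume. The restriction on $\eta$ holds automatically below, since only modifications of good families occur. Define

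$$\Pi_\alpha=1_{\rm good}(\omega)\,\mathcal A(\omega(0),\omega(T))\prod_{i\ \rm odd}Z_i(\omega)^{-1}\ Q_\alpha .$$

By (20), the marginal of $\Pi_\alpha$ in $\omega$ is $1_{\rm good}P$ times a factor $\asymp\xi^3$. Its mass is thus at least $c\xi^3$.

Next consider triples $(\omega',x,y)$ with $x\in B_0$ and $y\in\omega'(0)\cap B_{2n}$. With counting measure in $y$, give them the measure

$$\nu=\mathcal A\big(\omega'(0)-y+x,\ \omega'(T)\big)\,\lambda(d\omega')\,dx .$$

Since $e^{-TK}\Psi=\Psi$, the mass of $\nu$ is exactly $\Gamma$. By (21), the image of $\Pi_\alpha$ has a density $b_\alpha$ relative to $\nu$. It vanishes unless $x$ is isolated, and

$$b_\alpha\le\hat b_\alpha(\omega',x,y):=\sum_{\substack{\sigma_{\rm even}\subset\omega'\\ \sigma_{2n}(0)=y}}\ \prod_{i\ \rm even}s_i(\sigma_i)\int\prod_{i\ \rm odd}\frac{\beta_i(d\sigma_i)}{Z_i(\omega)} .$$

Summing over $y$ and integrating over the isolated points $x$, of volume $v(\omega')\asymp\xi^3$, gives

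$$f_\alpha(\omega'):=v(\omega')\prod_{i\ \rm even}Z_i(\omega')\ \Big\langle\prod_{i\ \rm odd}Z_i(\omega)^{-1}\Big\rangle . \tag{22}$$

In this average $x$ is uniform, the even paths are chosen independently with probabilities $s_i/Z_i(\omega')$, and the odd paths are then drawn from the $\beta_i$.

For routes $\alpha,\alpha'$ with latitude indices $l_j,l'_j$, let $I$ count the $j$ with $|l_j-l'_j|\le C_1$. We take $C_1$ so large that this condition holds whenever $e'_j$ is a neighbor of an edge of $\alpha$.

**Lemma 10.** For $\Pi_\alpha$-almost every $(\omega,\omega',x,y)$,

$$b_{\alpha'}(\omega',x,y)\le C\xi^{-4}f_{\alpha'}(\omega')\le C\xi^{-4}e^{CI/\Lambda^3}f_{\alpha'}(\omega). \tag{23}$$

Moreover,

$$\int1_{\rm good}\,f_{\alpha'}\,dP\le C\,\Gamma/\xi . \tag{24}$$

*Proof.* Every family appearing in (23) is a modification of the good family $\omega$, so Lemma 9 applies. Prescribing $x$ and the last even path changes only the first and last odd factors in (22), each by a bounded ratio. The density of $x$ is at most $C\xi^{-3}$, and each choice of the last path has probability at most $C/\xi$. This is the first inequality.

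Call stage $i$ *touched* if $e'_i$ is a neighbor of an edge of $\alpha$. At most $I$ stages are touched, including the first and the last. Compare (22) for the route $\alpha'$, evaluated at $\omega$ and at $\omega'$.

At an untouched even stage the available paths and their weights coincide, so we make the same choice in both averages. If $i$ is odd and stages $i-1,i,i+1$ are untouched, the two laws $\beta_i$ then coincide. Drawing the same path makes the two factors $Z_i$ equal. At most $3I$ factors remain, and by Lemma 9 each changes by $1+O(\Lambda^{-3})$. This is the second inequality.

For (24), use the variables of the route $\alpha'$. By (21), the left side equals

$$\int1_{\rm good}(\omega')\,\mathcal A(\omega'(0),\omega'(T))\prod_{i\ \rm odd}Z_i(\omega)^{-1}\,dQ_{\alpha'} .$$

Rewrite this using (20). On the support $s_1/Z_1\le C/\xi$, and each other odd choice sums to at most 1. The result is at most

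$$\frac C\xi\int\lambda(d\omega)\sum_{x\in\omega(0)\cap B_0}\int_{B_{2n}}dy\ \mathcal A\big(\omega(0)-x+y,\ \omega(T)\big)=\frac{C\,\Gamma}\xi .\qquad\square$$

Lemma 10 and the marginal of $\Pi_\alpha$ give

$$\int b_\alpha b_{\alpha'}\,d\nu=\int b_{\alpha'}\,d\Pi_\alpha\le C\xi^{-2}\,\Gamma\,e^{CI/\Lambda^3}. \tag{25}$$

**Averaging over routes.** We use a finite version of the unpredictable walks of Refs. [11,12]. Let $p=\lfloor\log_2n\rfloor+1\le C\Lambda$, and let $U_{s,k}$ be independent and uniform on $[-1,1]$. For $0\le j\le n$ put

$$l_j=l_{2n-j}=\Big\lfloor\frac1p\sum_{i<j}\ \sum_{s=0}^{p-1}U_{s,\lfloor i/2^s\rfloor}\Big\rfloor .$$

This defines a route. The interval $[j,j+k)$ contains a dyadic block of length at least $k/4$, whose variable is not used before step $j$. Given the variables used before step $j$, each value of $l_{j+k}$ therefore has probability at most $Cp/k$, for $j+k\le n$.

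Take two independent routes, and let $I_1$ be the part of $I$ with $1\le j\le n$. Given the second route and the past of the first, the expected number of further encounters is at most $Cp\ln n\le C\Lambda^2$. Iterating gives $E\binom{I_1}{k}\le(C\Lambda^2)^k$. Since $I\le2I_1+2$, it follows that $E\,e^{CI/\Lambda^3}$ is bounded.

Let $\bar b$ be the average of $b_\alpha$ over routes. The Schwarz inequality and (25) yield

$$c\,\xi^6\le\Big(\int\bar b\,d\nu\Big)^2\le\Gamma\int\bar b^{\,2}\,d\nu\le C\xi^{-2}\,\Gamma^2 .$$

This is (19). Proposition 2 and the theorem are proved. $\square$

## IV. DISCUSSION

We first restore physical units. Take $\mu=R^{2-12s}$ with $1/12<s<1/6$, so that $a/a_{ho}\asymp N^{-s}$. The cloud has radius of order $aN^{1/3}$ and mean density of order $a^{-3}$. The theorem gives

$$\frac{N_0}N=N^{4s-2/3+o(1)},\qquad N_0=N^{4s+1/3+o(1)} .$$

The condensate orbital lies in a surface shell of width $aN^{4s-1/3+o(1)}$. This width is also sharp up to logarithms. By (7) and the hard core, a shell near $|x|=R$ that carries half the weight of $\phi_0$ must have width at least $cN_0/R^2$.

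The Monte Carlo studies [2,3] found a condensate peaked at the edge of a small cloud. The theorem shows that at large $N$ the separation becomes complete. Almost all atoms lie in a region where $\phi_0$ has almost no weight. The condensate fraction then tends to zero, although the condensate number diverges as a power of $N$.

The mean field parameter $Na/a_{ho}$ does not control this regime. Up to logarithms, the condensate fraction depends only on $N^{1/6}a/a_{ho}$ and falls as its inverse fourth power. The number of condensed atoms is, to the same accuracy, the number in the layer where the local chemical potential is of order $\hbar^2/ma^2$.

The core estimate rests on two competing exponents. The free volume decreases as $W^{-3/2}$, while radial layering can raise the density by a factor of order at most $W^{1/3}$, away from the center. Their product $W^{-7/6}$ is integrable at large $W$, and this is why the core loses to the surface. The argument does not require the core to be a crystal, and it does not show that the core has no condensate at all.

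The result has three limitations.

1. It concerns the particle numbers selected by a chemical potential. These include every $N$ if $E_n$ is convex in $n$, which we have not proved.
2. The logarithmic powers are far from optimal, so the bounds give no numerical prediction for clouds of a hundred atoms.
3. Lemma 5 uses spherical symmetry, and (3) requires a surface layer many atoms thick. Elliptical traps, and the limit $N\to\infty$ at fixed $a/a_{ho}$, are not covered.
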